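\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\Hh}{\dot H^{1/2}}

\title{The threshold theorem for Chern-Simons-Schr\"odinger in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

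\begin{abstract}
We prove global wellposedness and scattering for the planar Chern-Simons-Schr\"odinger system in its critical space $L^2$, for large data and with no symmetry assumption. The result holds for all data if the coupling constant satisfies $g<1$, and for all data with charge below that of the ground state if $g\ge1$. This threshold is sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Chern-Simons-Schr\"odinger model of Jackiw and Pi \cite{JP} describes a planar gas of particles which carry magnetic flux in proportion to their charge. Its unknowns are a complex field $\phi$ and a real potential $(A_0,A)$, $A=(A_1,A_2)$, on $\R^{1+2}$. Write
\[
D_t=\partial_t+iA_0,\quad D=\nabla+iA,\quad \rho=|\phi|^2,\quad J=\Im(\bar\phi D\phi),\quad x^\perp=(-x_2,x_1).
\]
For a coupling constant $g\in\R$ the equations are
\begin{equation}\label{CSS}
D_t\phi=iD\cdot D\phi+ig\rho\phi,\qquad \partial_tA-\nabla A_0=J^\perp,\qquad \curl A=-\tfrac12\rho .
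\end{equation}
They are gauge and Galilean invariant, and they conserve the charge and the energy
\[
M(\phi)=\int|\phi|^2dx,\qquad E(\phi)=\int|D\phi|^2-\frac g2|\phi|^4\,dx .
\]
The scaling $\phi\mapsto\lambda\phi(\lambda^2t,\lambda x)$ leaves $M$ unchanged, so the critical space is $L^2$. Expanding $\|(D_1\pm iD_2)\phi\|_2^2$ gives the Bogomolnyi inequality $\|D\phi\|_2^2\ge\frac12\|\phi\|_4^4$. The problem is therefore defocusing for $g<1$.

Berg\'e, de Bouard and Saut \cite{BBS} solved \eqref{CSS} locally in $H^2$ and found solutions which blow up. Lim \cite{Lim} proved local wellposedness in $H^s$, $s\ge1$, and Ataei \cite{At} found the sharp condition on the charge for global existence at finite energy. Oh and Pusateri \cite{OP} proved scattering for small, regular and localized data. Below the energy space, Liu, Smith and Tataru \cite{LST} obtained local wellposedness for small data in $H^s$, $s>0$. They named global wellposedness for small $L^2$ data as the real objective, which logarithmic divergences kept out of reach. For \emph{equivariant} data, where the derivative term $A\cdot\nabla\phi$ reduces to a potential, Liu and Smith \cite{LS} proved global wellposedness and scattering in $L^2$ up to the ground state threshold. This is the equivariant counterpart of Dodson's theorems \cite{D1,D2} for the mass critical NLS.

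Here we prove the large data threshold theorem in $L^2$ without any symmetry. It is stated in the next section, once the gauge has been fixed.

\section{Gauge selection}

We work in the Coulomb gauge $\nabla\cdot A=0$. Unlike the heat gauge of \cite{LST}, it respects time reversal and the pseudoconformal symmetry. Let
\[
p=-i\nabla,\qquad K(x)=-\frac{x^\perp}{4\pi|x|^2},\qquad j=\Im(\bar\phi\nabla\phi).
\]
Then $A=A[\phi]=K*\rho$ and $A_0=-2K*J$, where the convolution of two vector fields includes their scalar product. The system becomes
\begin{equation}\label{eq}
(i\partial_t+\Delta)\phi=\cN(\phi):=2A\cdot p\phi+W\phi,\qquad W=A_0+|A|^2-g\rho .
\end{equation}
The threshold is
\[
M_g=\inf\{M(\psi):\ \psi\in H^1\setminus\{0\},\ E(\psi)\le0\}.
\]
Thus $M_g=\infty$ for $g<1$. For $g\ge1$ the function $\sqrt8/(1+|x|^2)$ has $E\le0$, so $M_g\le8\pi$. This variational problem is studied in \cite{ALN}; in particular $M_1=8\pi$.

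\begin{thm}\label{main}
Let $g\in\R$ and $\mathcal U=\{\phi_0\in L^2(\R^2):M(\phi_0)<M_g\}$.

a) Schwartz data in $\mathcal U$ have global Schwartz solutions to \eqref{eq}. The solution map extends uniquely to a locally Lipschitz map
\[
\mathcal U\ni\phi_0\mapsto\phi\in C_b(\R;L^2)\cap L^4(\R\times\R^2).
\]

b) For each $\phi_0\in\mathcal U$ there are $\phi_\pm\in L^2$ with $\|\phi(t)-e^{it\Delta}\phi_\pm\|_{2}\to0$ as $t\to\pm\infty$. The maps $\phi_0\mapsto\phi_\pm$ are locally bi-Lipschitz bijections of $\mathcal U$.

c) If $g\ge1$, there is a nonzero standing wave of charge $M_g$. Hence the threshold is sharp.
\end{thm}

As in \cite{LST}, a rough solution is the unique limit of smooth ones. It also solves \eqref{eq} in distributions, with the derivative terms interpreted by \eqref{crofton} below. Our $L^4$ bound is locally uniform in $\phi_0$. We do not prove that it depends on $M(\phi_0)$ alone.

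The core of the proof is that a small high frequency tail stays small for all time. Wang \cite{W} recently reproved Dodson's defocusing theorem by such a direct route, using a modified energy, the bilinear virial identity of Planchon and Vega \cite{PV} and the pseudoconformal transformation (see also \cite{Tao}). Our bootstrap, with frequency envelopes and interaction Morawetz bounds for all pairs of dyadic pieces, is modeled on the small data work of Ifrim and Tataru \cite{IT1,IT2}. Two further ingredients make it work for \eqref{eq}.

The first is an $n$-particle Morawetz inequality which is coercive for every charge below $M_g$, once $n$ is large (Section \ref{s:mor}). The two- and four-particle inequalities of \cite{CKSTT,CHVZ} require a defocusing sign. The idea of combining local Galilean boosts with a sharp Gagliardo-Nirenberg inequality is due to Dodson \cite{D2}.

The second is a frequency localization which is gauge covariant to first order (Section \ref{s:err}). With it, the long range potentials enter the leading error terms only through the Lorentz force, which is local and has a null structure.

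We also need a short time difference estimate (Sections \ref{s:fs} and \ref{s:lin}). For this we write the Coulomb kernel as an average of kernels supported on lines, and use the bilinear estimate of Ozawa and Tsutsumi \cite{OT}. Hadama \cite{Ha} has built a small data $L^2$ theory for one dimensional equations on that estimate. The one dimensional case of Lemma \ref{l:ret}(b), and the use of logarithmic coordinates to prove it, appear there.

\section{Reductions using the Coulomb gauge}

Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For dyadic $\lambda$ let $P_{\le\lambda}=\chi(p/\lambda)$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$. Put $\phi_{\le\lambda}=P_{\le\lambda}\phi$, $\phi_1=\phi_{\le1}$, and $\phi_\lambda=P_\lambda\phi$ for $\lambda\ge2$. We write $u^z=u(\cdot+z)$ for spatial translates. An \emph{average of translates} of $u$ is $\int u^zd\nu(z)$, with $\nu$ a complex measure of total variation $O(1)$. In mixed norms the time exponent comes first. Implicit constants may depend on $g$ and on a fixed bound $M_0<M_g$ for the charge.

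The Hardy-Littlewood-Sobolev inequality gives
\begin{equation}\label{hls}
\|K*(u\bar v)\|_4\ls\|u\|_2\|v\|_4 .
\end{equation}
Since $\|\psi\|_4^2\ls\|\psi\|_2\|\nabla|\psi|\|_2$ and $|\nabla|\psi||\le|D\psi|$, it follows that $\|D\psi\|_2\approx\|\nabla\psi\|_2$ at bounded charge. Here $D=\nabla+iA[\psi]$.

\begin{lem}\label{l:coer}
There is $g'>\max(g,0)$ such that $\|D\psi\|_2^2\ge\frac{g'}2\|\psi\|_4^4$ whenever $M(\psi)\le M_0$. In particular $E(\psi)\approx\|\nabla\psi\|_2^2$ for such $\psi$. Moreover, Theorem \ref{main}(c) holds.
\end{lem}

\begin{proof}
For $g<1$ take $g'=1$. Let $g\ge1$, and suppose that $\|\psi_n\|_4=1$, $M(\psi_n)\to M'\le M_g$ and $\limsup E(\psi_n)\le0$. Then $\psi_n$ is bounded in $H^1$, and after translations a subsequence has a weak limit $\psi\ne0$. Put $r_n=\psi_n-\psi$. By \eqref{hls} and local compactness, $A[\psi_n]-A[\psi]-A[r_n]\to0$ in $L^4$, while $A[r_n]$ is bounded in $L^4$ and tends to zero in $L^4_{loc}$. Hence
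\[
(\nabla+iA[\psi_n])\psi_n=(\nabla+iA[\psi])\psi+(\nabla+iA[r_n])r_n+o_{L^2}(1),
\]
and the second term on the right tends weakly to zero. With the Brezis-Lieb lemma, $E(\psi_n)=E(\psi)+E(r_n)+o(1)$. As $\lim M(r_n)<M_g$, we have $E(r_n)\ge0$ for large $n$. Thus $E(\psi)\le0$, and so $M(\psi)=M'=M_g$.

If no $g'$ existed, there would be such a sequence with $M'\le M_0$, a contradiction. Applied to a minimizing sequence for $M_g$, the argument gives $\psi\neq0$ with $M(\psi)=M_g$ and $E(\psi)\le0$. By continuity $E\ge0$ on $\{M=M_g\}$, so $\psi$ is a constrained minimizer. Therefore $-\Delta\psi+\cN(\psi)=\omega\psi$ for some real $\omega$, and $e^{-i\omega t}\psi$ solves \eqref{eq}.
\end{proof}

By \cite[Theorem 1.1]{Lim}, \eqref{eq} is locally wellposed in $H^s$ for each $s\ge1$, and $H^s$ solutions persist while their $H^1$ norm stays bounded. Lemma \ref{l:coer} then shows that $H^\infty$ solutions of charge below $M_g$ are global. Their coefficients $A,W$ are bounded with all derivatives, locally in time, so weighted energy estimates propagate the Schwartz class. The symmetry $\phi\mapsto\bar\phi(-t,x_1,-x_2)$ allows us to consider only $t\ge0$. Theorem \ref{main} will follow from two estimates for Schwartz solutions of charge at most $M_0$.

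\begin{prop}\label{p:tail}
If $\delta>0$ is small enough and $\|\min(|p|,1)\phi(0)\|_2\le\delta$, then
\[
\sup_t\|\phi(t)-\phi_{\le\Lambda}(t)\|_2\ls\Lambda^{-1}+\delta^{1/2}\qquad\text{for all dyadic }\Lambda\ge1.
\]
\end{prop}

\begin{prop}\label{p:stab}
There are $\ep_0,\tau_0>0$, depending only on $g$ and $M_0$, with the following property. If $\|\phi(0)-\phi_{\le1}(0)\|_2\le\ep_0$ and $\|\phi(0)-\phi'(0)\|_2\le\ep_0$, then on $[0,\tau_0]$
\[
\|\phi\|_X\ls1,\qquad\|\phi-\phi'\|_X\ls\|\phi(0)-\phi'(0)\|_2 .
\]
Here $X\subset L^\infty L^2\cap L^4L^4$ is the space defined in Section \ref{s:fs}.
\end{prop}

We record two facts about the nonlinearity. First, $\nabla\cdot A=0$ and $\curl A=-\rho/2$ give $\rho A^\perp=\nabla|A|^2-2\nabla\cdot(A\otimes A)$. Since $J=j+\rho A$, we obtain
\begin{gather}
W=-2K*j-g\rho+Q,\qquad Q=2\Delta^{-1}\partial_k\partial_l(A_kA_l),\label{W}\\
\partial_tA-\nabla W=j^\perp+g\nabla\rho-2\nabla\cdot(A\otimes A).\label{euler}
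\end{gather}
Second, as $K*\nabla\rho=0$, we have $\cN(\phi)=\cC(\phi,\phi,\phi)+(Q-g\rho)\phi$, where
\[
\cC(u_1,u_2,u_3)(x)=-2i\int K(x-y)\cdot(\nabla_x+\nabla_y)\big(u_1(x)\bar u_2(y)\big)\,u_3(y)\,dy .
\]
For $e\in\mathbb S^1$ define a function on $\R^3$ by
\[
(u\otimes_e\bar v)(r,x',y')=u(re+x'e^\perp)\,\bar v(re+y'e^\perp).
\]
Parametrize a pair of points $x,y$ by the line through them, each line being counted twice. Then $|x-y|^{-1}dx\,dy=\frac12de\,dr\,dx'dy'$ and $4\pi|x-y|K(x-y)=\sgn(x'-y')e$. Hence
\begin{equation}\label{crofton}
\la\cC(u_1,u_2,u_3),\zeta\ra=\frac1{4\pi i}\int_{\mathbb S^1}\int_{\R^3}\sgn(x'-y')\,\partial_r(u_1\otimes_e\bar u_2)\,\overline{\zeta\otimes_e\bar u_3}.
\end{equation}

\section{Function spaces}\label{s:fs}

Formula \eqref{crofton} leads us to set
\[
T_{e,v}u=|\partial_r|^{1/2}(u\otimes_e\bar v),\qquad[u,v]_I=[v,u]_I=\sup_e\|T_{e,v}u\|_{L^2(I\times\R^3)} .
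\]
A \emph{unit wave} is a function $e^{it\Delta}f$ with $\|f\|_2=1$. Let $\mathcal GF=\int_{-\infty}^te^{i(t-t')\Delta}F(t')dt'$.

\begin{lem}\label{l:ret}
Uniformly in the unit waves $v_1,v_2$ and the directions $e_1,e_2$:

a) $[v_1,v_2]_\R\ls1$;

b) $T_{e_2,v_2}\,\mathcal G\,T_{e_1,v_1}^*$ is bounded on $L^2(\R\times\R^3)$.
\end{lem}

\begin{proof}
We use the space-time Fourier transform for which free waves live on $\tau=|\xi|^2$. For a unit wave $v=e^{it\Delta}f$, the transform of $T_{e,v}^*H$ has the form
\[
F(\tau,\xi)=\int|B|^{1/2}h(\tau-|\eta|^2,\xi-\eta,\xi\cdot e^\perp)\hat f(\eta)\,d\eta,\qquad B=(\xi-\eta)\cdot e,
\]
with $\|h\|_{L^2(\R^4)}\approx\|H\|_2$. The map $(\xi,\eta)\mapsto(|\xi|^2-|\eta|^2,\xi-\eta,\xi\cdot e^\perp)$ has Jacobian $2|B|$. So Cauchy-Schwarz in $\eta$ gives
\begin{equation}\label{F1}
\sup_{\omega\in\R}\|F(|\xi|^2+\omega,\xi)\|_{L^2_\xi}\ls\|h\|_2 .
\end{equation}
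The case $\omega=0$ is dual to (a). If $h$ is supported in $|B|\approx\kappa$, only those $\eta$ with $|(\xi-\eta)\cdot e|\ls\kappa$ contribute, and Cauchy-Schwarz also gives
\begin{equation}\label{F2}
\|F\|_{L^2_{\tau,\xi}}\ls\kappa\|h\|_2 .
\end{equation}
Both bounds remain true when $h,\hat f$ are replaced by their absolute values.

For (b) we must bound $\int F_1\bar F_2\,(\tau-|\xi|^2+i0)^{-1}$ by $\|h_1\|_2\|h_2\|_2$. We may take $h_l,\hat f_l\in C_c^\infty$, with $h_l$ vanishing near $B_l=0$. By continuity we may assume $c=e_1\cdot e_2\ne0$. The Dirac part of the denominator is controlled by \eqref{F1}. In the principal value part, which is an integral in $(\tau,\xi,\eta_1,\eta_2)$, we insert $\chi_0((\tau-|\xi|^2)/\Omega)$ and its complement. Here $\chi_0=\chi(4\,\cdot)$ and $\Omega=2B_1B_2/c$.

On the support of the complement, $|\tau-|\xi|^2|\gtrsim|B_1B_2|$. Take absolute values and decompose dyadically into $|B_l|\approx\kappa_l$, say with $\kappa_1\le\kappa_2$, and $|\tau-|\xi|^2|\approx\nu$. Use \eqref{F2} for $F_1$ and \eqref{F1} for $F_2$. The resulting factor is
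\[
\sum_{\nu\gtrsim\kappa_1\kappa_2}\nu^{-1}\kappa_1\nu^{1/2}\ls(\kappa_1/\kappa_2)^{1/2},
\]
and Schur's test sums over $\kappa_1,\kappa_2$.

In the remaining part use the variables $b_l=\xi-\eta_l$, $\theta=\xi-\eta_1-\eta_2$ and $\varsigma=\tau-|\eta_1|^2-|\eta_2|^2$. Then
\[
\eta_2=b_1-\theta,\quad\eta_1=b_2-\theta,\quad\xi=b_1+b_2-\theta,\quad\tau-|\xi|^2=\varsigma+|\theta|^2-2b_1\cdot b_2 .
\]
Freeze $\varsigma$, $\theta$, $b_1\cdot e_2^\perp$ and $b_2\cdot e_1^\perp$. The free variables are $\alpha_1=b_1\cdot e_2$ and $\alpha_2=b_2\cdot e_1$. The product $\Phi_1=h_1\overline{\hat f_2}$ does not depend on $\alpha_2$, and its $L^2$ norm in the other six variables is $\approx\|h_1\|_2$. The symmetric statement holds for $\Phi_2=h_2\overline{\hat f_1}$. Also $dB_l=c\,d\alpha_l$ and $\tau-|\xi|^2=\Omega_0-\Omega$, where $\Omega_0$ depends only on the frozen variables.

In each quadrant put $|B_l|=e^{s_l}$ and $\Psi_l(s_l)=|B_l/c|^{1/2}\Phi_l$, which preserves $L^2$ norms. The integral in $\alpha_1,\alpha_2$ either vanishes or equals
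\[
\pm\frac12\iint k(s_0-s_1-s_2)\Psi_1(s_1)\overline{\Psi_2(s_2)}\,ds_1ds_2,\qquad k(s)=\mathrm{p.v.}\,\frac{\chi_0(e^s-1)}{e^s-1},
\]
for some $s_0$. Since $\hat k$ is bounded, this is $\ls\|\Psi_1\|_2\|\Psi_2\|_2$. Cauchy-Schwarz in the frozen variables ends the proof.
\end{proof}

Let $I$ be a compact interval and $u\in C(I;L^2)$. For a subinterval $I'$, let $u_{I'}$ be the free wave which agrees with $u$ at the left endpoint of $I'$. Set
\[
\osc_{I'}u=\|u-u_{I'}\|_{L^\infty(I';L^2)}+\sup_{v\text{ unit wave}}[u-u_{I'},v]_{I'} .
\]
With $\omega$ ranging over finite nonatomic measures on $I$, define
\begin{align*}
\|u\|_{X(I)}&=\|u\|_{L^\infty L^2}+\inf\big\{\omega(I)^{1/2}:\ \osc_{I'}u\le\omega(I')^{1/2}\text{ for all }I'\big\},\\
\|F\|_{Y(I)}&=\inf\Big\{\omega(I)^{1/2}:\ \Big|\int_{I'}\la F,\zeta\ra dt\Big|\le\omega(I')^{1/2}\|\zeta\|_{X(I')}\text{ for all }I',\zeta\Big\}.
\end{align*}
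These are norms, since $(\sum\theta_l\omega_l(I')^{1/2})^2\le\sum\theta_l\omega_l(I')$ for convex combinations. We use the second one only for $F\in L^1L^2$.

\begin{prop}\label{p:XY}
Let $I=[0,T]$. Uniformly in $T$ we have:

a) $\|u\|_{L^4L^4}\ls\|u\|_X$ and $[u,v]_I\ls\|u\|_X\|v\|_X$;

b) $\|u\|_X\ls\|u(0)\|_2+\|(i\partial_t+\Delta)u\|_Y$;

c) $\|F\|_Y\ls\min(\|F\|_{L^1L^2},\|F\|_{L^{4/3}L^{4/3}})$ and $\|\cC(u_1,u_2,u_3)\|_Y\ls[u_1,u_2]_I\|u_3\|_X$.
\end{prop}

\begin{proof}
(a) We use the dyadic refinement argument of rough path theory \cite{Ly}. Let $\|u\|_X=\|v\|_X=1$. Choose nested partitions of $I$, the $k$-th having $2^k$ intervals $I'$, such that $|I'|\ls2^{-k}|I|$ and $\osc_{I'}u+\osc_{I'}v\ls2^{-k/2}$. On each such $I'$ put
\[
U_k=u\otimes_e\bar v-(u-u_{I'})\otimes_e\overline{(v-v_{I'})}.
\]
Then $U_k\to u\otimes_e\bar v$ in distributions, and $\||\partial_r|^{1/2}U_0\|_2\ls1$. On a child $I''$ of $I'$,
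\[
U_{k+1}-U_k=(u_{I''}-u_{I'})\otimes_e\overline{(v-v_{I'})}+(u-u_{I''})\otimes_e\overline{(v_{I''}-v_{I'})}.
\]
Each term contains a free wave of norm $O(2^{-k/2})$. Hence $|\partial_r|^{1/2}(U_{k+1}-U_k)$ has $L^2$ norm $O(2^{-k})$ on $I''$, and $O(2^{-k/2})$ on $I$. This is summable. Likewise, by the Strichartz estimate, successive differences of $\sum_{I'}1_{I'}u_{I'}$ are $O(2^{-k/4})$ in $L^4L^4$.

(b) Let $F=(i\partial_t+\Delta)u$, and let $\omega$ be admissible in the definition of $\|F\|_Y$. Testing against free waves gives $\|u-u_{I'}\|_{L^\infty(I';L^2)}\le\omega(I')^{1/2}$. Next, for a unit wave $v$ and $H\in C_c^\infty(I'\times\R^3)$,
\[
|\la T_{e,v}(u-u_{I'}),H\ra|=\Big|\int_{I'}\la F,\zeta\ra dt\Big|,\qquad\zeta(t)=\int_t^\infty e^{i(t-t')\Delta}T_{e,v}^*H(t')\,dt' .
\]
On $I''\subset I'$ we have $\zeta-\zeta_{I''}=-\mathcal GT_{e,v}^*(1_{I''}H)$. So Lemma \ref{l:ret} gives $\osc_{I''}\zeta\ls\|1_{I''}H\|_2$ and $\|\zeta\|_{X(I')}\ls\|H\|_2$. Thus $\osc_{I'}u\ls\omega(I')^{1/2}$.

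(c) This follows from (a) and \eqref{crofton}. Take $d\omega/dt$ to be a multiple of $\|F(t)\|_2$, of $\|F(t)\|_{4/3}^{4/3}$, or of $\int\|T_{e,u_2}u_1(t)\|_2^2\,de$.
\end{proof}

\section{The linear part of $\cN(\phi)$}\label{s:lin}

In this section we prove Proposition \ref{p:stab}. Let $I=[0,T]$ with $T\le1$, and put $v=e^{it\Delta}\phi_{\le1}(0)$ and $a=A[v]$. The operator $2a\cdot p$ does not become small as $T\to0$, so it has to be included in the linear flow.

\begin{lem}\label{l:lin}
If $w$ is Schwartz in $x$ and $(i\partial_t+\Delta-2a\cdot p)w=F$, then $\|w\|_X\ls\|w(0)\|_2+\|F\|_Y$.
\end{lem}

\begin{proof}
Write $p_e=p\cdot e$, and define
\[
\|w\|_{LE}=\sup_{e,r_0}\|\la x\cdot e-r_0\ra^{-1}\la p_e\ra^{1/2}w\|_{L^2L^2},\qquad\|w\|_Z=\|w\|_{L^\infty L^2}+\|w\|_{LE}.
\]
Since $v$ has bounded frequency, $a$ and its derivatives are bounded. Moreover $|v(t)|^2\ls\la x\ra^{-10}*|v(0)|^2$ and $|\nabla a(t)|\ls\la x\ra^{-2}*|v(0)|^2$. Therefore
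\begin{equation}\label{lines}
\|v(t)\|_{L^2(x\cdot e=r)}^2+\sup_{x\cdot e=r}|\nabla a(t)|\ls\int\la r-y\cdot e\ra^{-2}|v(0,y)|^2dy .
\end{equation}
The commutator of $\la\partial_r\ra^{1/2}$ with a Lipschitz Hilbert space valued function of $r$ is bounded on $L^2$. Thus \eqref{lines} gives $[w,v]_I\ls\|w\|_Z$. Also $2a\cdot pw-\cC(w,v,v)$ is a bounded function times $w$.

Let $w^\sharp$ solve the free equation with data $w(0)$ and source $F$. Then $\mathsf f:=\|w^\sharp\|_X\ls\|w(0)\|_2+\|F\|_Y$. The difference $w^\flat=w-w^\sharp$ solves the equation of the lemma with zero data and source $F^\flat=2a\cdot pw^\sharp$. By \eqref{crofton} and the preceding remarks,
\[
\Big|\int_0^t\la F^\flat,\zeta\ra\Big|\ls\mathsf f\,\|\zeta\|_Z .
\]
As $a\cdot p$ is symmetric, $\|w^\flat\|_{L^\infty L^2}^2\ls\mathsf f\|w^\flat\|_Z$.

For the $LE$ norm we use a positive commutator. Let $q(\xi)=\xi/\la\xi\ra$, and let $\Gamma$ be the symmetric part of $\arctan(x\cdot e-r_0)\,q(p_e/\Lambda)$, with $\Lambda$ large. Zero order multipliers in one variable are bounded on the weighted $L^2$ spaces above, so $\Gamma$ is bounded on $Z$. Write $a_\perp=a\cdot e^\perp$ and $p_\perp=p\cdot e^\perp$. Modulo operators of norm $O_\Lambda(1)$ on $L^2$, the one dimensional symbolic calculus gives
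\begin{align*}
i[p^2,\Gamma]&\equiv2\la p_e\ra^{1/2}\la x\cdot e-r_0\ra^{-2}\la p_e\ra^{1/2},\\
[a\cdot p,\Gamma]&\equiv\la p_\perp\ra^{1/2}[a_\perp,\Gamma]\,q(p_\perp)\la p_\perp\ra^{1/2}.
\end{align*}
The operator $[a_\perp,\Gamma]$ acts on each line $x\cdot e^\perp=r$ separately. By Schur's test its norm there is $\ls\Lambda^{-1}\sup_{x\cdot e^\perp=r}|\nabla a|$. Differentiating $\la\Gamma w^\flat,w^\flat\ra$ and using \eqref{lines} in the direction $e^\perp$, we get
\[
\|w^\flat\|_{LE}^2\le C\Lambda^{-1}\|w^\flat\|_{LE}^2+C_\Lambda\big(\|w^\flat\|_{L^\infty L^2}^2+\mathsf f\|w^\flat\|_Z\big).
\]
For large $\Lambda$ this gives $\|w^\flat\|_Z\ls\mathsf f$. Hence $[w,v]_I+\|w\|_{L^\infty L^2}\ls\mathsf f$, so $\|2a\cdot pw\|_Y\ls\mathsf f$. Proposition \ref{p:XY}(b) concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:stab}]
Let $\tilde\cN(u)=\cN(u)-2a\cdot pu$. We claim that for $\|r\|_X,\|r'\|_X\le1$ and $w=r-r'$,
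\begin{equation}\label{lip}
\|\tilde\cN(v+r)-\tilde\cN(v+r')\|_Y\ls(\|r\|_X+\|r'\|_X+T^{1/4})\|w\|_X .
\end{equation}
By \eqref{W} and \eqref{hls}, the terms coming from $(Q-g\rho)\phi$ are bounded in $L^{4/3}L^{4/3}$ by products containing three $L^4L^4$ norms. These are acceptable because $\|v\|_{L^4L^4}\ls T^{1/4}$. Terms from $\cC$ which contain $r$ or $r'$ in addition to $w$ are covered by Proposition \ref{p:XY}. So is $\cC(v,v,w)$, because $[v,v]_I\ls T^{1/2}$. The two terms left are $\cC(w,v,v)-2a\cdot pw$ and
\[
\cC(v,w,v)=2\big(K*(\bar wv)\big)\cdot pv-2\big(K*(\bar w\,pv)\big)v .
\]
Both are $O(\|w\|_2)$ in $L^2$ at each time. This proves \eqref{lip}.

Now $r=\phi-v$ solves
\[
(i\partial_t+\Delta-2a\cdot p)r=\cN(v)+\tilde\cN(v+r)-\tilde\cN(v),\qquad\|\cN(v)\|_{L^1L^2}\ls T.
\]
The function $y(T)=\|\cN(\phi)\|_{Y([0,T])}$ is continuous and vanishes at $0$, since $\cN(\phi)\in L^1L^2$. Also $\|r\|_X\ls\ep_0+y(T)$. As long as $y(T)$, $\ep_0$ and $T$ are small, Lemma \ref{l:lin} and \eqref{lip} give $\|r\|_X\ls\ep_0+T$, and then $y(T)\ls\ep_0+T$. By continuity these bounds hold up to a fixed time $\tau_0$. The same applies to $r'=\phi'-v$. One more application of Lemma \ref{l:lin} and \eqref{lip}, now to $r-r'$, gives the difference bound.
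\end{proof}

\section{Morawetz estimates}\label{s:mor}

The following inequalities for functions on $\R^2$ will be used repeatedly:
\begin{equation}\label{dens}
\|\varrho\|_4+\||x-z|^{-1/2}\varrho\|_2\ls\|\varrho\|_{\Hh},\qquad\|\varrho\|_2+\big\||x|^{-1}*|\varrho|\big\|_\infty\ls\|\varrho\|_1^{1/3}\|\varrho\|_4^{2/3}.
\end{equation}
Weights $\Theta(t,x)$ are measured in the scale invariant algebra norm
\[
\|\Theta\|_\cM=\|\Theta\|_{L^\infty L^\infty}+\|\nabla\Theta\|_{L^\infty L^{2,\infty}}.
\]
Multiplication by $\Theta$ is bounded on $L^3$, and also on $\dot W^{1,3/2}$ because $\dot W^{1,3/2}\subset L^{6,3/2}$. By interpolation,
\begin{equation}\label{mult}
\|\Theta\varrho\|_{\Hh}\ls\|\Theta\|_\cM\|\varrho\|_{\Hh}.
\end{equation}
On a time interval $I$ we put $\|F\|_*=\sup\{|\int_I\int\Theta F|:\|\Theta\|_\cM\le1\}$.

Let $u\in C^1(I;\mathcal S)$, and let $a$ be a real vector field which is bounded with all derivatives. In this section only, we write
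\[
D_a=\nabla+ia,\quad\rho=|u|^2,\quad J=\Im(\bar uD_au),\quad \mathsf T=2\Re(\overline{D_au}\otimes D_au)-\tfrac12\nabla^2\rho-\tfrac g2\rho^2\,\mathrm{Id}.
\]
The defects in the local conservation laws are
\begin{equation}\label{defect}
F_0=\partial_t\rho+2\nabla\cdot J,\qquad F_1=\partial_tJ+\nabla\cdot \mathsf T .
\end{equation}
They vanish for solutions of \eqref{CSS}, because the Lorentz force $J^\perp\rho+2(\curl A)J^\perp$ is zero. Set
\[
\mathfrak m(u)=\|\rho\|_{L^\infty L^1}+\|F_0\|_*,\qquad\mathfrak p(u)=\|J\|_{L^\infty L^1}+\|F_1\|_* .
\]

\subsection{Two particles}
Let $\mathcal H$ be the set of smooth convex $h:\R^2\to\R$ with $|\nabla h|\le1$ and $|\nabla^2h(x)|\le|x-z|^{-1}$ for some $z$. For a vector function $G(t,x,y)$ let
\[
\|G\|_{\mathcal H}^2=\sup_{h\in\mathcal H}\int_I\iint\bar G\cdot\nabla^2h(x-y)G\,dx\,dy\,dt,
\]
and define
\[
\cB(u,v)=\big\|(\nabla_x+\nabla_y)\big(u(x)\bar v(y)\big)\big\|_{\mathcal H}.
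\]
This is unchanged when $u$ or $v$ is translated. We have
\begin{equation}\label{radon}
\|u\bar v\|_{L^2\Hh}\ls\cB(u,v).
\end{equation}
Indeed, taking $h=(\ep^2+|x|^2)^{1/2}$ and $\ep\to0$ shows that $\cB^2\gtrsim\int_{\mathbb S^1}\|\partial_r(u\otimes_e\bar v)\|_2^2\,de$. For fixed $t,r$, the kernel $\partial_r(u\otimes_e\bar v)$ has rank at most two, so its trace is bounded by $\sqrt2$ times its Hilbert-Schmidt norm. That trace is the $r$ derivative of the Radon transform of $u\bar v$, and Plancherel's theorem gives \eqref{radon}.

\begin{lem}\label{l:two}
For two pairs $(u,a)$ and $(u',a')$, the function $G=D_au(x)\overline{u'(y)}+u(x)\overline{D_{a'}u'(y)}$ satisfies
\[
\|G\|_{\mathcal H}^2\le C(g)\Big[\mathfrak m(u')\big(\mathfrak p(u)+\|\rho\|_{L^2\Hh}^2\big)+\mathfrak m(u)\big(\mathfrak p(u')+\|\rho'\|_{L^2\Hh}^2\big)\Big].
\]
\end{lem}

\begin{proof}
This is the computation of \cite{PV}. By \eqref{defect}, the time derivative of
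\[
\iint\nabla h(x-y)\cdot\big(J(x)\rho'(y)-\rho(x)J'(y)\big)
\]
equals
\begin{equation}\label{pv}
2\iint\bar G\cdot\nabla^2h\,G-\frac g2\iint\Delta h(x-y)\big(\rho(x)^2\rho'(y)+\rho(x)\rho'(y)^2\big)
\end{equation}
plus the defects paired with weights such as $\nabla h*\rho'$ and $\nabla h*J'$. Since $\|\nabla h*\varrho\|_\cM\ls\|\varrho\|_{L^\infty L^1}$, the lemma follows from \eqref{dens}.
\end{proof}

A change of connection by $\alpha$ produces errors of the form
\[
\cE(\alpha;u,u')=\sup_z\int_I\iint\frac{|\alpha(x)u(x)|^2|u'(y)|^2}{|x-y-z|}\,dx\,dy\,dt .
\]
With $U'=|x|^{-1}*|u'|^2$, H\"older's inequality gives
\begin{equation}\label{Ebd}
\cE(\alpha;u,u')\le\min\Big(\|\alpha\|_{L^3L^\infty}^2\|u\|_{L^\infty L^2}^2\|U'\|_{L^3L^\infty},\ \|\alpha u\|_{L^2L^2}^2\|U'\|_{L^\infty L^\infty}\Big).
\end{equation}

\subsection{Many particles}
For $g>0$ the last term in \eqref{pv} has the wrong sign. The next result overcomes this for all charges below the threshold.

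\begin{prop}\label{p:mor}
If $\|u\|_{L^\infty L^2}^2\le M_0$, then
\[
\|\rho\|_{L^2\Hh}^2\ls(1+\mathfrak m(u))\,\mathfrak p(u)+\cE(a-A[u];u,u).
\]
\end{prop}

We first localize Lemma \ref{l:coer}.

\begin{lem}\label{l:loc}
Let $0<g''<g'$. If $\psi\in\mathcal S$, $M(\psi)\le M_0$ and $B$ is a disk of radius $R$, then
\[
\frac{g''}2\int_B|\psi|^4\le\int_{2B}|(\nabla+iA[\psi])\psi|^2+\frac{C_{g''}}{R^{2}}\int_{2B\setminus B}|\psi|^2 .
\]
\end{lem}

\begin{proof}
Split $2B\setminus B$ into $k$ annuli of equal width. One of them, $\Omega$, carries charge at most $M_0/k$. Let $B'$ be the open disk bounded by the outer circle of $\Omega$. Take a cutoff $\zeta\in C_c^\infty(B')$ with $\zeta=1$ on $B'\setminus\Omega$ and $|\nabla\zeta|\ls k/R$. The charge outside $B'$ generates a curl free field in $B'$. So in $B'$,
\[
A[\psi]=A[\zeta\psi]+K*\big(1_\Omega(1-\zeta^2)|\psi|^2\big)+\nabla\theta
\]
for some $\theta$. Apply Lemma \ref{l:coer} to $e^{i\theta}\zeta\psi$ and use \eqref{hls}:
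\[
\sqrt{g'/2}\,\|\zeta\psi\|_4^2\le\|D\psi\|_{L^2(2B)}+CkR^{-1}\|\psi\|_{L^2(2B\setminus B)}+Ck^{-1/2}\|\psi\|_{L^4(2B\setminus B)}\|\zeta\psi\|_4 .
\]
Finally $\|\psi\|_{L^4(2B\setminus B)}^2\ls\|D\psi\|_{L^2(2B)}+R^{-1}\|\psi\|_{L^2(2B\setminus B)}$. It remains to take $k$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:mor}]
\textbf{Step 1: Reduction.} In \eqref{pv} take $u'=u$ and $a'=a$. The first term can only decrease if $G$ is replaced by $(\nabla_x+\nabla_y)|u(x)||u(y)|$. So by \eqref{radon},
\begin{equation}\label{two}
\|\rho\|_{L^2\Hh}^2\ls\mathfrak m(u)\mathfrak p(u)+\max(g,0)\int_I\int\rho^2\,(|x|^{-1}*\rho).
\end{equation}
We may thus assume $g>0$. For $n$ points $x_l\in\R^2$ with mean $\bar x$, put
\[
h(x_1,\dots,x_n)=\Big(\sum_l|x_l-\bar x|^2\Big)^{1/2},\qquad Z_n=\int h^{-3}\prod_l\rho(x_l)\,dx_l .
\]
For every $\ell\in(0,1)$ we have
\begin{equation}\label{refined}
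\int\rho^2\,(|x|^{-1}*\rho)\le C\ell^{1/2}\|\rho\|_4^2+C_{\ell,n}Z_n .
\end{equation}
To see this, scale so that $\|\rho\|_4=1$. By \eqref{dens} the left side is $\ls\||x|^{-1}*\rho\|_\infty\ls1$. If every disk of radius $1/\ell$ has charge at most $\ell^2$, then splitting the convolution at the distances $\ell$ and $1/\ell$ gives $|x|^{-1}*\rho\ls\ell^{1/2}$. Otherwise $Z_n\gtrsim_n\ell^{2n+3}$. In view of \eqref{two} and \eqref{refined}, it suffices to bound $\int_IZ_n$ for one $n$ depending on $g,M_0$.

\textbf{Step 2: The identity.} Let
\[
\mathcal I=\sum_k\int\nabla_kh\cdot J(x_k)\prod_{l\ne k}\rho(x_l).
\]
We have $|\nabla h|=1$ and $\nabla^2h=h^{-1}\Pi$. Here $\Pi$ is the orthogonal projection of $\R^{2n}$ whose kernel is $\{(\xi+bx_l)_l:\xi\in\R^2,\ b\in\R\}$. Since $h\gtrsim|x_k-x_l|$, the defects enter $d\mathcal I/dt$ paired with weights in $\cM$. Their total contribution, as well as $|\mathcal I|$, is $\ls_n(1+\mathfrak m)\mathfrak p$.

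To write the other terms, fix a time at which $u\ne0$. Let $\E$ be the expectation for independent points with law $\rho/M(u)$. Put $w_l=(J/\rho)(x_l)$, $\mathbf w=(w_l)_l$ and $\sigma=(\nabla|u|/|u|)(x_1)$. By \eqref{defect} and symmetry, the other terms of $d\mathcal I/dt$ add up to $nM(u)^n\mathcal P$, where
\[
\mathcal P=\E\Big[2\cK-\tfrac12\Delta_1^2h-\tfrac g2\rho(x_1)\Delta_1h\Big],\qquad\cK=h^{-1}\big(|(\Pi\mathbf w)_1|^2+\sigma\cdot\Pi_{11}\sigma\big).
\]
The integrations by parts are legitimate, as $h^{-3}$ is locally integrable for $n\ge3$. With $\alpha=a-A[u]$, the proposition will follow once we show that for large $n$
\begin{equation}\label{goal}
\mathcal P\ge\E\,h^{-3}-C\,\E\,|\alpha(x_1)|^2h^{-1}.
\end{equation}
In the rest of the proof all constants are independent of $n$.

Fix $x_2,\dots,x_n$, with mean $y$, and let $r=h(x_2,\dots,x_n)$ and $q=1-1/n$. Then $h^2=r^2+q|x_1-y|^2$. Put $\vartheta=r^2/h^2$. In polar coordinates about $y$, the block $\Pi_{11}$ has angular eigenvalue $q$ and radial eigenvalue $q\vartheta$. Direct calculation gives
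\[
\Delta_1h=\frac{q(1+\vartheta)}h\le\frac2h,\qquad-\Delta_1^2h=\frac{q^2(15\vartheta^2-6\vartheta-1)}{h^3}\ge\frac{q^2(8-24(1-\vartheta))}{h^3}.
\]
Since $h^2-r^2=q^{-1}|x_1-\bar x|^2$, we have
\begin{equation}\label{avg}
\text{the average of $h^2-r^2$ over the choice of the omitted point is }h^2/(n-1).
\end{equation}
In particular $\E(1-\vartheta)h^{-3}=\frac1{n-1}\E h^{-3}$. So for large $n$,
\begin{equation}\label{P1}
\mathcal P\ge2\,\E\cK+3\,\E h^{-3}-g\,\E\rho(x_1)h^{-1}.
\end{equation}

Let $\xi,b$ minimize $\sum_{l\ge2}|w_l-\xi-bx_l|^2$. They do not depend on $x_1$. Put $\tilde w_l=w_l-\xi-bx_l$. The vector $(0,\tilde w_2,\dots,\tilde w_n)$ is orthogonal to $\ker\Pi$, and therefore $(\Pi\mathbf w)_1=\Pi_{11}\tilde w_1$.

\textbf{Step 3: The point $x_1$ lies among the others.} Let $B$ be the disk with center $y$ and radius $\ep r/\sqrt q$. On $2B$,
\[
\cK\ge q^2(1+4\ep^2)^{-5/2}r^{-1}(|\tilde w_1|^2+|\sigma|^2).
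\]
Fix $g''\in(g,g')$ and apply Lemma \ref{l:loc} to $\psi=e^{-i(\xi\cdot x+b|x|^2/2)}u$. For this function, $|(\nabla+iA[\psi])\psi|^2=\rho(|\tilde w_1-\alpha|^2+|\sigma|^2)$ at $x_1$. Fix $\ep$ small, and note that $1-\vartheta\gtrsim1$ outside $B$. For some $c>0$ and all large $n$ we obtain
\begin{equation}\label{P2}
g\,\E\,1_B(x_1)\frac{\rho(x_1)}h\le(2-2c)\,\E\cK+C\,\E\frac{1-\vartheta}{h^3}+C\,\E\frac{|\alpha(x_1)|^2}h .
\end{equation}

\textbf{Step 4: The point $x_1$ is far from the others.} Split the complement of $B$ into dyadic annuli $\Omega$, with radii $R$ and charges $m_\Omega$. On $\Omega$ we have $h\approx R$. Write $\partial_\tau$ for the tangential derivative. The one dimensional Sobolev inequality in each polar variable gives
\[
\int_\Omega\rho^2\ls m_\Omega\big(\|\nabla|u|\|_{L^2(\Omega)}+R^{-1}m_\Omega^{1/2}\big)\big(\|\partial_\tau|u|\|_{L^2(\Omega)}+R^{-1}m_\Omega^{1/2}\big).
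\]
The angular eigenvalue of $\Pi_{11}$ does not degenerate, and $m_\Omega\le M_0$. Hence
\begin{equation}\label{P3}
g\,\E\,1_{B^c}(x_1)\frac{\rho(x_1)}h\le c\,\E\cK+C\,\E\frac{1-\vartheta}{h^3}+C\mathcal R,\qquad\mathcal R=\E\sum_\Omega1_\Omega(x_1)m_\Omega\frac{|\sigma|^2}h .
\end{equation}
To estimate $\mathcal R$, add one more independent point $x_0$, so that $m_\Omega\le M_0\,\mathbb P(x_0\in\Omega)$. Let $r_+=h(x_0,x_2,\dots,x_n)$ and $h_+=h(x_0,x_1,\dots,x_n)\ge h$. If $x_0$ and $x_1$ lie in the same annulus, then
\[
r_+^2-r^2=q|x_0-y|^2\approx h^2\approx h_+^2 .
\]
The quantity $|\sigma|^2h_+^{-3}$ is symmetric in $x_0,x_2,\dots,x_n$. Applying \eqref{avg} to these $n$ points, we get
\[
\mathcal R\ls\E\frac{|\sigma|^2(r_+^2-r^2)}{h_+^3}=\frac1{n-2}\,\E\frac{|\sigma|^2r^2}{h_+^3}\le\frac1{n-2}\,\E\frac{\vartheta|\sigma|^2}h\ls\frac1n\,\E\cK .
\]
For large $n$, this bound and \eqref{avg}--\eqref{P3} give \eqref{goal}.
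\end{proof}

\section{Bilinear estimates}\label{s:bil}

In Sections \ref{s:bil}--\ref{s:boot} we work on $I=[0,T]$, and no constant depends on $T$. We assume that for some positive sequence with $\sum c_\lambda^2\ls1$,
\begin{equation}\label{H}
\|\phi_\lambda\|_{L^\infty L^2}\le c_\lambda,\qquad\cB(\phi_\lambda,\phi_\mu)\le\lambda^{1/2}c_\lambda c_\mu\qquad(1\le\mu\le\lambda).
\end{equation}
The constants may depend on the bound for $\sum c_\lambda^2$, but not otherwise on the sequence. All bounds below are uniform under separate translations of the factors, so they pass to averages of translates.

\begin{lem}\label{l:bil}
For $\mu\le\lambda$ we have $\|\phi_\lambda\bar\phi_\mu\|_{L^2\Hh}\ls\mu^{1/2}c_\lambda c_\mu$. If $\lambda\ge8\mu$, then
\begin{equation}\label{trans}
\mu^{-1}\|\phi_\lambda\phi_\mu\|_{L^2L^2}^2+\mu^{-1/2}\int_I\iint\frac{|\phi_\lambda(x)|^2|\phi_\mu(y)|^2}{|x-y|^{3/2}}\ls\lambda^{-1}c_\lambda^2c_\mu^2 .
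\end{equation}
\end{lem}

\begin{proof}
Let $h_0$ be radial with $h_0'(0)=0$ and $h_0''(r)=\la r\ra^{-3/2}$. A fixed multiple of $\mu^{-1}h_0(\mu x)$ belongs to $\mathcal H$, and its Hessian is $\gtrsim\mu\la\mu x\ra^{-3/2}$. For $\lambda\ge8\mu$ and fixed $x-y$, the function $\phi_\lambda(x)\bar\phi_\mu(y)$ has frequency $\approx\lambda$. So \eqref{H} gives
\[
\int_I\iint\mu\la\mu(x-y)\ra^{-3/2}|\phi_\lambda(x)|^2|\phi_\mu(y)|^2\ls\lambda^{-1}c_\lambda^2c_\mu^2 .
\]
Now \eqref{trans} follows from $|\phi_\mu|^2\ls\mu^2\la\mu x\ra^{-10}*|\phi_\mu|^2$. The first claim follows from \eqref{trans} if $\lambda\ge8\mu$, and from \eqref{radon} otherwise.
\end{proof}

Fix $L=2^{20}$ and define
\begin{gather*}
\beta_\lambda=\sum_\mu\min\Big(\frac\mu\lambda,\frac\lambda\mu\Big)^{1/6}c_\mu,\qquad\gamma_\lambda=\Big(\sum_{\mu\ge32\lambda}c_\mu^2\Big)^{1/2},\qquad\check c_\lambda=\sum_{\lambda/L<\mu\le L\lambda}c_\mu,\\
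k_\lambda=\lambda^{-1/2}\sup_z\|\phi_{\le L\lambda}\bar\phi_{\le L\lambda}^{\,z}\|_{L^2\Hh}.
\end{gather*}
By Lemma \ref{l:bil}, $k_\lambda\ls\beta_\lambda^2\ls1$. When studying one frequency $\lambda$ we rescale it to $1$ and drop the subscript from these four quantities. The dyadic pieces are then indexed by $\mu\ge1/\lambda$, and the lowest one contains all lower frequencies. The bounds \eqref{H} and Lemma \ref{l:bil} keep their form.

\section{Estimates on $A$, $W$}

We work at unit scale, and $V$ stands for either $A$ or $W$. By \eqref{W} these fields are sums of multilinear expressions in $\phi,\bar\phi$, so they can be evaluated on distinct inputs.

Let $k\ls1$. A family of functions is \emph{$k$-admissible} if its members have frequency at most $2L$, are $O(1)$ in $L^\infty L^2$, and satisfy $\sup_z\|u_1\bar u_2^z\|_{L^2\Hh}\ls k$ for all members $u_1,u_2$. Adding averages of translates, such as derivatives, preserves this property.

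\begin{lem}\label{l:low}
If all inputs belong to a $k$-admissible family, then
\begin{gather*}
\|u_1\bar u_2\|_{L^3L^2}+\|A\|_{L^3L^\infty}+\|\nabla V\|_{L^3L^2}\ls k^{2/3},\\
\|\nabla V\|_{L^2\Hh}\ls k,\qquad\|\nabla(A\otimes A)\|_{L^{3/2}L^2}\ls k^{4/3}.
\end{gather*}
\end{lem}

\begin{proof}
For the quadratic expressions, use \eqref{dens} and the $L^2$ boundedness of $\nabla K*$. The last bound follows by the product rule, and it also holds for $\nabla Q$. Since $Q$ has bounded frequency and $\|\nabla Q\|_{L^\infty L^2}\ls1$, interpolation in time gives the other bounds for $Q$.
\end{proof}

For any field write $V^\hi=V[\phi]-V[\phi_{\le L}]$. These parts are measured against low frequency waves, in the translation invariant seminorm
\[
\|F\|_\sharp=\sup_z\ \sup_{\mu\le2^{10}}\ \mu^{-1/3}c_\mu^{-2}\int_I\int|F|\,|\phi_\mu^z|^2 .
\]

\begin{lem}\label{l:high}
Let $\tilde P=P_{\le2^{10}}$. Each of
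\[
\tilde P\rho^\hi,\quad\tilde Pj^\hi,\quad\nabla\tilde PV^\hi,\quad|A^\hi|^2,\quad(A\otimes A)^\hi
\]
has $\sharp$ seminorm $O(\gamma)$. Moreover $\|bA^\hi\|_\sharp\ls\gamma\|b\|_{L^3L^\infty}$.
\end{lem}

\begin{proof}
In the quadratic expressions, $\tilde P$ retains only pairs of inputs with comparable frequencies $\nu\ge L/4$. The kernels of $\tilde P$, $\nabla\tilde P$ and $\nabla\tilde PK*$ are $O(\la x\ra^{-2})$, and the derivative in $j$ costs a factor $\nu$. So \eqref{trans} bounds these expressions by $\sum_\nu c_\nu^2\ls\gamma^2$.

For the rest, write $A^\hi=A'+A''$ with $A'=2K*\Re\big((\phi-\phi_{\le L})\bar\phi_{\le L/8}\big)$. The product here has frequency $\gtrsim1$, so $\|A'\|_{L^2L^2}\ls\gamma$ by \eqref{trans}. By Bernstein's inequality, \eqref{dens} and Lemma \ref{l:bil},
\[
\|\phi_\mu\|_{L^\infty L^\infty}\ls\mu c_\mu,\qquad\||\phi_\mu|^2\|_{L^6L^2}\ls\mu^{2/3}c_\mu^2 .
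\]
These give the required bounds for $|A'|^2$ and $bA'$.

Next, $|A''|^{1/2}\ls\sum_{\nu\ge L/4}Y_\nu^{1/2}$, where $Y_\nu=|x|^{-1}*|\phi_\nu|^2$. We have $Y_\nu\ls\nu c_\nu^2$ and $Y_\nu^{3/2}\le c_\nu\,|x|^{-3/2}*|\phi_\nu|^2$. So \eqref{trans} gives, for $q\in\{\frac32,2\}$,
\[
\int_I\int Y_\nu^q|\phi_\mu^z|^2\ls\nu^{q-5/2}c_\nu^{2q}\mu^{1/2}c_\mu^2,\qquad\text{hence}\qquad\int_I\int|A''|^q|\phi_\mu^z|^2\ls\gamma^{2q}\mu^{1/2}c_\mu^2 .
\]
The case $q=2$ bounds $|A''|^2$. The case $q=\frac32$ bounds $bA''$, by H\"older's inequality and $\int_I\int|b|^3|\phi_\mu^z|^2\le\|b\|_{L^3L^\infty}^3c_\mu^2$.

The bound for $(A\otimes A)^\hi$ now follows by taking $b=A[\phi_{\le L}]$. It implies the one for $\nabla\tilde PQ^\hi$, because the kernel of $\nabla\tilde P\Delta^{-1}\partial_k\partial_l$ is $O(\la x\ra^{-3})$, hence integrable.
\end{proof}

\section{The frequency localized equations}\label{s:err}

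Let $m=\chi$ (the ball case) or $m=\chi-\chi(2\,\cdot)$ (the annulus case, where $\lambda\ge2$), and let $m'=\nabla m$. Define
\begin{equation}\label{cov}
a=P_{\le\lambda}A,\qquad u=m(p/\lambda)\phi+\lambda^{-1}a\cdot m'(p/\lambda)\phi .
\end{equation}
These are the first two terms in the expansion of $m((p+a)/\lambda)\phi$. Note that $\|\lambda^{-1}a\|_\cM\ls1$ and that $u$ has frequency at most $4\lambda$. Put
\[
(\tilde\phi_\lambda,\hat c_\lambda)=\begin{cases}(\phi_{\le2\lambda},\ \beta_\lambda)&\text{in the ball case,}\\(\phi_{\lambda/2}+\phi_\lambda+\phi_{2\lambda},\ c_{\lambda/2}+c_\lambda+c_{2\lambda})&\text{in the annulus case.}\end{cases}
\]
Then $m(p/\lambda)\phi$ and $m'(p/\lambda)\phi$ are averages of translates of $\tilde\phi_\lambda$. Let $E_a(u)=\int|D_au|^2-\frac g2|u|^4$.

\begin{prop}\label{p:err}
Assume \eqref{H}. Then the defects \eqref{defect} of the pair \eqref{cov} satisfy
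\[
\|F_0\|_*+\lambda^{-1}\|F_1\|_*+\lambda^{-2}\sup_{t\in I}|E_a(u)(t)-E_a(u)(0)|\ls\Sigma_\lambda,
\]
where $\Sigma_\lambda=\hat c_\lambda\beta_\lambda\gamma_\lambda+\min(\beta_\lambda^2\hat c_\lambda\check c_\lambda,\ k_\lambda^2)$.
\end{prop}

\begin{proof}
Rescale to $\lambda=1$ and write $P=P_{\le1}$.

\textbf{Step 1: The equation for $u$.} Let $w=PW$ and $\mathcal L=i\partial_t-p^2-2a\cdot p-w$. Then
\[
\mathcal L\phi=R:=2((1-P)A)\cdot p\phi+((1-P)W)\phi .
\]
The Lorentz force associated with $\mathcal L$ is the vector operator
\[
\mathsf F=\partial_ta-\nabla(w-|a|^2)+2(\curl a)(p+a)^\perp .
\]
By \eqref{euler} it can be written without time derivatives:
\begin{equation}\label{force}
\mathsf F=(Pj)^\perp-(P\rho)p^\perp+g\nabla P\rho-2\nabla\cdot P(A\otimes A)+2a\cdot\nabla a .
\end{equation}
We have $[\mathcal L,m(p)]=[m(p),2a\cdot p+w]$ and
\[
[\mathcal L,a_k]=i\partial_ta_k+2i\nabla a_k\cdot p+2ia\cdot\nabla a_k+\Delta a_k .
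\]
For a function $b$ write $[m(p),b]=-i\nabla b\cdot m'(p)+\mathsf R(b)$. The first order terms of the two commutators combine into $\mathsf F$, and $f:=\mathcal Lu$ is given by
\begin{equation}\label{f}
\begin{split}
f={}&\big(m(p)+a\cdot m'(p)\big)R+(i\mathsf F+\Delta a)\cdot m'(p)\phi\\
&+a\cdot[m'(p),2a\cdot p+w]\phi+2\mathsf R(a)\cdot p\phi+\mathsf R(w)\phi .
\end{split}
\end{equation}
Define also
\[
f'=\mathsf Fu-u\,(g\nabla+\tfrac i2\nabla^\perp)|u|^2 .
\]
From $i\partial_tu=(p+a)^2u+(w-|a|^2)u+f$ one computes
\begin{gather*}
F_0=2\Im(\bar uf),\qquad F_1=\Re(\bar uf'+\bar fD_au-\bar uD_af),\\
\frac d{dt}E_a(u)=2\Re\int\overline{(p+a)u}\cdot f'+2\Im\int\overline{\big((p+a)^2u-g|u|^2u\big)}\,f .
\end{gather*}
The $\nabla^\perp$ term in $f'$ contributes nothing to these formulas.

Call a polynomial in $a$, its derivatives and $|u|^2$ a \emph{coefficient}. Coefficients are bounded in $\cM$. Since $f$ has bounded frequency, $\nabla f$ is an average of translates of $f$. So it suffices to prove, for $y\in\{f,f'\}$ and $\|\Theta\|_\cM\le1$, that
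\begin{equation}\label{test}
|\la y,\zeta\ra|\ls\Sigma,\qquad\zeta=\Theta\tilde\phi^z,
\end{equation}
where the pairing is over $I\times\R^2$.

\textbf{Step 2: The terms.} Through \eqref{force} and \eqref{f} we regard $y=y[\phi]$ as a polynomial in $\phi(t)$, which can be evaluated on any function. Put $\psi=\phi_{\le L}$ and $\psi_0=\sum_{\mu\le1/L}\phi_\mu$. Then
\begin{equation}\label{vanish}
y[\psi_0]=0 .
\end{equation}
Indeed, $m$ is constant near the origin, so each term of \eqref{f} vanishes. In the annulus case $u=0$. In the ball case $u=\psi_0$ and $a=A[\psi_0]$, and $f'=0$ follows from $\bar\psi_0\,p\psi_0=j-\frac i2\nabla\rho$.

In the commutators in \eqref{f} we may replace $\phi$ by $\phi_{\le4}$. Expand them by Taylor's formula. Up to coefficients and averages of translates of the factors, $y$ is a finite sum of terms of the following types:
\begin{align*}
&(1)\ \ n(p)\big[((1-P)V)\,\partial_V\phi\big],&&(2)\ \ (\nabla^2PV)u',&&(3)\ \ a(\nabla PV)u',\\
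&(4)\ \ (Pj)u'-(P\rho)pu',&&(5)\ \ \big(\nabla P(A\otimes A)\big)u',&&(6)\ \ u'\nabla(\Theta'u'\bar u').
\end{align*}
Here $n\in\{m,m'\}$, $\partial_A=\nabla$ and $\partial_W=1$. Each $u'$ is an average of translates of $\phi_{\le4}$, the same one in both terms of (4), and $\Theta'$ is a coefficient. We have used $\rho=-2\curl A$, and that $\nabla a$ is an average of translates of $a$.

\textbf{Step 3: Low frequency inputs.} Suppose that all inputs, and the function standing for $\tilde\phi$ in $\zeta$, belong to a $k$-admissible family. We claim that each type gives $O(k^2)$ when paired with $\zeta$, for any coefficients bounded in $\cM$.

Types (1), (2) and (6) are bounded by two $L^2\Hh$ norms, by \eqref{mult} and Lemma \ref{l:low}. For (1), note that $\|(1-P)V\|_{\dot H^{-1/2}}\ls\|\nabla V\|_{\Hh}$. For (3) use $L^3L^\infty\times L^3L^2\times L^3L^2$, and for (5) use $L^{3/2}L^2\times L^3L^2$. In (4), write $P$ as an average of translations, and take $\rho=u_1\bar u_2$ and $j=\frac12(\bar u_2\,pu_1+u_1\overline{pu_2})$. The null structure is the identity
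\[
j\,u'-\rho\,pu'=\tfrac12u'\,p(u_1\bar u_2)-u_1\,p(u'\bar u_2).
\]
This again leads to two $L^2\Hh$ norms, and the claim is proved.

It gives $|\la y[\psi],\zeta\ra|\ls k^2$ directly. Next, by Lemma \ref{l:bil} the family
\[
\psi,\quad\psi_0,\quad\beta\check c^{-1}(\psi-\psi_0),\quad\beta\hat c^{-1}\tilde\phi
\]
is $\beta^2$-admissible. By \eqref{vanish}, $y[\psi]$ is a sum of multilinear terms with one input equal to $\psi-\psi_0$. Hence also $|\la y[\psi],\zeta\ra|\ls\beta^2\hat c\check c$.

\textbf{Step 4: High frequency inputs.} It remains to show that $|\la y[\phi]-y[\psi],\zeta\ra|\ls\hat c\beta\gamma$. The coefficients for $\phi$ and $\psi$ differ by $O(\gamma)$ in $\cM$, because $\|\phi-\psi\|_{L^\infty L^2}\ls\gamma$. By Step 3, changing them in $y[\psi]$ costs $O(\gamma\beta^3\hat c)$. The factors $u'$ are the same for $\phi$ and $\psi$, so this disposes of type (6). Cauchy-Schwarz gives
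\[
\int_I\int|F|\,|u'|\,|\zeta|\ls\|F\|_\sharp\,\beta\hat c .
\]
Thus Lemma \ref{l:high} handles types (2), (4) and (5). It also handles (3), where the difference of the fields is $a\nabla PV^\hi+(PA^\hi)\nabla PV[\psi]$ and $\|\nabla PV[\psi]\|_{L^3L^\infty}\ls1$.

Decompose (1) into the pieces $n(p)[P_\kappa V\,\partial_V\phi_\mu]$ with $\kappa\ge2$. Such a piece vanishes unless $\mu\le4\kappa$. If $\kappa\le2^7$, then $\phi_\mu=\psi_\mu$ and $P_\kappa V^\hi$ is an average of translates of $\nabla\tilde PV^\hi$. So the previous argument applies.

If $\kappa\ge2^8$, then also $\mu\ge\kappa/8\ge32$, and we estimate the terms for $\phi$ and $\psi$ separately. The argument is the same for both. Let $V_\kappa$ denote $\kappa P_\kappa A$ or $P_\kappa W$. Lemmas \ref{l:low} and \ref{l:high}, applied at the scale $\kappa$, split it as $V_\kappa'+V_\kappa''$ with
\[
\|V_\kappa'\|_{L^2L^2}\ls\beta_\kappa^2\ls\kappa^{1/6}\beta,\qquad\int_I\int|V_\kappa''|\,|\phi_\nu^z|^2\ls\gamma\,(\nu/\kappa)^{1/3}c_\nu^2\quad(\nu\le4\kappa).
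\]
For $V_\kappa'$ we use $\|\phi_\mu\tilde\phi^z\|_{L^2L^2}\ls\kappa^{-1/2}c_\mu\hat c$, which follows from \eqref{trans}. For $V_\kappa''$ we use Cauchy-Schwarz. The total is
\[
\ls\hat c\sum_{\mu\ge32}c_\mu\big(\mu^{-1/3}\beta+\mu^{-1/6}\gamma\big)\ls\hat c\beta\gamma .
\]
This proves \eqref{test}.
\end{proof}

\section{The high frequency tail}\label{s:boot}

We now prove Proposition \ref{p:tail}. Define
\[
c_\lambda=C_0(\lambda^{-s}+d_\lambda),\qquad d_\lambda=\delta^{1/2}\lambda^{-1/12}+\sum_{\mu\ge2}\min\Big(\frac\mu\lambda,\frac\lambda\mu\Big)^{1/12}\|\phi_\mu(0)\|_2 .
\]
The last sum is $O(\delta)$ in $\ell^2_\lambda$. We will choose $C_0$ large, then $s\ge3$ large, then $\delta$ small. The proposition follows once \eqref{H} is known for every $T$.

Since $\phi$ is a Schwartz solution and $c_\lambda\ge\lambda^{-s}$, the supremum of the ratios of the two sides in \eqref{H} is continuous in $T$. It is at most $\frac12$ for $T=0$. So we may assume \eqref{H}, and must improve it by a factor $\frac12$. Below, $C_1$ denotes constants which depend only on $g$ and $M_0$. Implicit constants may also depend on $C_0$, but not on $s$. We write $o(1)$ for quantities which tend to zero as $\delta\to0$ for fixed $C_0$ and $s$, uniformly in $T$ and in the frequencies.

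\subsection{The large part of the solution}
Take a dyadic $N\approx\delta^{-1/6}$ and put $\ep=\delta^{1/2}$. Then
\[
\check c_N+\gamma_N+\|\phi-\phi_{\le N/L}\|_{L^\infty L^2}\ls\ep .
\]
Let $(u,a)$ be the pair \eqref{cov} for the ball of radius $N$. We have $\Sigma_N\ls\ep$ and $\|u-\phi\|_{L^\infty L^2}\ls\ep$. So Lemma \ref{l:coer} and Proposition \ref{p:mor} apply to $u$, with a slightly larger $M_0<M_g$.

The density $P_{\le N}\rho-|u|^2$ has frequency $O(N)$ and is $O(\ep)$ in $L^1$. Hence $\alpha=a-A[u]$ is $O(N\ep)$ in $L^\infty$, and $E(u)=E_a(u)+O(N^2\ep)$. Initially $\|\nabla u\|_2\ls N\ep$. Proposition \ref{p:err} and Lemma \ref{l:coer} therefore give, throughout $I$,
\begin{equation}\label{energy}
\|\nabla u\|_2+\|D_au\|_2+\|\nabla\phi_{\le N}\|_2\ls N\ep^{1/2}\approx\delta^{1/12}.
\end{equation}
It follows that $\mathfrak m(u)\ls1$ and $\mathfrak p(u)\ls\delta^{1/12}$.

Next write $\alpha=P_{\le N}A^\hi+K*\varrho$, where $A^\hi$ refers to the scale $N$ and $\varrho=P_{\le N}|\phi_{\le LN}|^2-|u|^2$. By Lemma \ref{l:high}, $\|(P_{\le N}A^\hi)u\|_{L^2L^2}^2\ls\ep$. Also $\|\varrho\|_{L^\infty L^1}\ls\ep$, while $\varrho$ and $|u|^2$ are $O(N^{1/2})$ in $L^2\Hh$. So \eqref{dens} and \eqref{Ebd} give $\cE(\alpha;u,u)\ls N\ep^{2/3}$. By Proposition \ref{p:mor},
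\[
\||u|^2\|_{L^2\Hh}^2\ls\delta^{1/12}.
\]
By \eqref{dens} and \eqref{Ebd} again, $\cE(A[u];u,u)\ls\delta^{1/12}$, and so $\cE(a;u,u)\ls\delta^{1/12}$. Lemma \ref{l:two} now yields $\cB(u,u)^2\ls\delta^{1/12}$. We apply \eqref{radon}, and remove the correction term in \eqref{cov} by \eqref{mult} and Lemma \ref{l:bil}. The result is
\begin{equation}\label{small}
\sup_z\|\phi_{\le N}\bar\phi_{\le N}^{\,z}\|_{L^2\Hh}^2\ls\delta^{1/12}.
\end{equation}
Finally, \eqref{dens} and \eqref{energy} give $\|A[\phi_{\le N}]\|_\infty\ls\|\nabla\phi_{\le N}\|_2\ls\delta^{1/12}$. Therefore
\begin{equation}\label{asmall}
\lambda^{-1}\|P_{\le\lambda}A\|_{L^\infty L^\infty}\ls\delta^{1/12}+\ep=o(1)\qquad(\lambda\ge1).
\end{equation}

\subsection{The dyadic pieces}
Let $(u_\lambda,a_\lambda)$ be the pair \eqref{cov}, for the ball if $\lambda=1$ and for the annulus if $\lambda\ge2$. The definition of $c_\lambda$ gives
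\begin{gather*}
\hat c_\lambda\ls\min(2^sc_\lambda,\beta_\lambda),\qquad\check c_\lambda\ls L^sc_\lambda,\\
\beta_\lambda\ls\lambda^{-1/6}+d_\lambda,\qquad\gamma_\lambda\ls(32\lambda)^{-s}+\delta^{1/2}\lambda^{-1/12}+\delta .
\end{gather*}
Put $\lambda_*=\delta^{-1/(100s)}$. For $\lambda\le\lambda_*$ we have $c_\lambda\ge\delta^{1/100}$, so $k_\lambda+\delta^{1/2}=o(1)c_\lambda$ by \eqref{small}. For $\lambda>\lambda_*$ we have $\beta_\lambda=o(1)$. In both ranges $\delta\beta_\lambda\ls\delta^{1/2}d_\lambda$. Considering the two ranges separately, we find
\[
k_\lambda=o(1),\qquad\beta_\lambda\gamma_\lambda\ls(32^{-s}+o(1))c_\lambda,\qquad\Sigma_\lambda\ls(16^{-s}+o(1))c_\lambda^2 .
\]
In the same way, using \eqref{mult},
\[
\lambda^{-1}\||u_\lambda|^2\|_{L^2\Hh}^2\ls\min(\hat c_\lambda^4,k_\lambda^2)=o(1)c_\lambda^2 .
\]

Let $\eta$ denote any quantity of size $O(2^{-s})+o(1)$. By \eqref{asmall}, $\|u_\lambda-\phi_\lambda\|_{L^\infty L^2}=o(1)c_\lambda$. Also $\|\phi_\lambda(0)\|_2\le C_1C_0^{-1}c_\lambda$ and $\|D_{a_\lambda}u_\lambda\|_2\le C_1\lambda\|u_\lambda\|_2$. The charge of $u_\lambda$ changes by at most $\|F_0\|_*$. So Proposition \ref{p:err} gives
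\begin{equation}\label{mp}
\|\phi_\lambda\|_{L^\infty L^2}^2+\mathfrak m(u_\lambda)+\lambda^{-1}\big(\mathfrak p(u_\lambda)+\||u_\lambda|^2\|_{L^2\Hh}^2\big)\le(C_1C_0^{-2}+\eta)c_\lambda^2 .
\end{equation}

Let $\mu\le\lambda$, and let $G$ be the function in Lemma \ref{l:two} for $(u_\lambda,a_\lambda)$ and $(u_\mu,a_\mu)$. Then
\[
\|G\|_{\mathcal H}^2\le C_1(C_1C_0^{-2}+\eta)^2\lambda c_\lambda^2c_\mu^2 .
\]
The difference between $G$ and $(\nabla_x+\nabla_y)(\phi_\lambda(x)\bar\phi_\mu(y))$ consists, up to averages of translates, of terms of two kinds. By \eqref{asmall}, those of the first kind are $o(1)$ times $(\nabla_x+\nabla_y)\big(\tilde\phi_\lambda(x)\overline{\tilde\phi_\mu(y)}\big)$. By \eqref{H} their squared norm is $o(1)\lambda c_\lambda^2c_\mu^2$. Those of the second kind are bounded by
\[
(|a_\lambda(x)|+|a_\mu(y)|)\,|\tilde\phi_\lambda(x)|\,|\tilde\phi_\mu(y)| .
\]
Split $a_\lambda$ into the part generated by $\phi_{\le L\lambda}$ and the rest. Then \eqref{Ebd} and Lemmas \ref{l:low} and \ref{l:high} give, for either order of $\lambda$ and $\mu$,
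\[
\cE(a_\lambda;\tilde\phi_\lambda,\tilde\phi_\mu)\ls\big(\lambda^{2/3}\mu^{1/3}k_\lambda^{4/3}+\mu\gamma_\lambda\big)\hat c_\lambda^2\hat c_\mu^2\ls\max(\lambda,\mu)\big(32^{-s}+o(1)\big)16^sc_\lambda^2c_\mu^2 .
\]
Altogether,
\begin{equation}\label{Bfinal}
\cB(\phi_\lambda,\phi_\mu)^2\le(C_1C_0^{-4}+\eta)\lambda c_\lambda^2c_\mu^2 .
\end{equation}
Choose $C_0$, $s$ and $\delta$ in this order, so that the factors in parentheses on the right of \eqref{mp} and \eqref{Bfinal} are less than $\frac14$. This closes the bootstrap and proves Proposition \ref{p:tail}.

\section{Conclusion}

Theorem \ref{main}(c) was proved in Lemma \ref{l:coer}. For (a), let $M(\phi_0)<M_0<M_g$. Choose $\Lambda$ and $\delta$ so that the bound in Proposition \ref{p:tail} is at most $\ep_0$. After rescaling, $\|\min(|p|,1)\phi_0\|_2<\delta$. Then Proposition \ref{p:tail} applies to all Schwartz data in a small $L^2$ ball around $\phi_0$.

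Given $T$, divide $[-T,T]$ into intervals of length at most $\tau_0\Lambda^{-2}$. Apply the rescaled Proposition \ref{p:stab} on these intervals in turn. If the ball is small enough, depending on $T$, any two of the solutions stay within distance $\ep_0$ at each step. So the solution map is Lipschitz from the Schwartz data in this ball into $X$ on each interval. It therefore extends uniquely to a locally Lipschitz map from $\mathcal U$ to $C([-T,T];L^2)\cap L^4L^4$. By Proposition \ref{p:XY}(a), \eqref{hls} and \eqref{crofton}, the equation passes to the limit in distributions. We obtain a group $\Phi_t$ of locally Lipschitz, charge preserving maps of $\mathcal U$.

It remains to treat $t\to\infty$. The operator $\cN$ commutes with multiplication by $e^{ib|x|^2}$, because $K(x-y)\cdot(x-y)=0$, and it has the same scaling as $\Delta$. Hence the pseudoconformal transformation
\[
\phi(t,x)=t^{-1}e^{i|x|^2/4t}\,\psi(-1/t,x/t)
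\]
carries Schwartz solutions $\psi$ on $[-1,0)$ to Schwartz solutions $\phi$ on $[1,\infty)$. It is an isometry for the $L^\infty L^2$ and $L^4L^4$ norms. Given $\phi_0\in\mathcal U$, let $\psi$ be the solution on $[-1,0]$ with $\psi(-1)=e^{-i|x|^2/4}\phi(1)$. By approximation it is related to $\phi$ by this formula. The bounds for $\psi$ on $[-1,0]$ then complete the proof of (a).

The same transformation carries $e^{it\Delta}\psi(0)$ to a free wave $e^{it\Delta}\phi_+$, and the map $\mathcal F:\psi(0)\mapsto\phi_+$ is unitary. Continuity of $\psi$ at $t=0$ gives $\|\phi(t)-e^{it\Delta}\phi_+\|_2\to0$. Finally,
\[
\phi_+=\mathcal F\,\Phi_1\big(e^{-i|x|^2/4}\,\Phi_1(\phi_0)\big)
\]
is a composition of locally bi-Lipschitz bijections of $\mathcal U$. Time reversal gives the same conclusions as $t\to-\infty$. This proves (b). \qed

\end{document}
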